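\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\Oc}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\J}{\mathcal J}
\newcommand{\sK}{\mathsf K}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\dad}{dad}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
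\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diag}{diag}

\title[Groupoid models of the smallest dimension]{Classifiable $C^*$-algebras have untwisted groupoid models of the smallest possible dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that each classifiable $C^*$-algebra is the $C^*$-algebra of a principal \'etale groupoid with dynamic asymptotic dimension at most two and with a unit space of dimension at most one. The unit space can be chosen totally disconnected precisely when the algebra has real rank zero. In particular, all unital UCT Kirchberg algebras, among them $\Oc_\infty$, have untwisted $C^*$-diagonals with Cantor spectrum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and motivation}
A \emph{groupoid model} for a $C^*$-algebra $A$ is an \'etale groupoid $G$ with $A\cong C^*_r(G)$. When $G$ is principal, $C_0(G^{(0)})$ is a $C^*$-diagonal of $A$. Conversely, every diagonal of a separable $C^*$-algebra arises in this way once a twist over $G$ is permitted \cite{Ku,Re08}. Two numbers measure the size of a model: the covering dimension of its unit space and its dynamic asymptotic dimension $\dad G$. Together they bound the nuclear dimension of $A$ \cite{GWY}.

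By a \emph{classifiable} $C^*$-algebra we mean a separable, simple, nuclear, $\mathcal Z$-stable one in the UCT class. Li \cite{Li} constructed diagonals in the stably finite classifiable algebras. They are untwisted if $K_0$ is torsion-free, and their spectrum has dimension at most one if in addition $K_1=0$. Evington and Sibbel \cite{ES3,ES4} found untwisted principal models with finite-dimensional unit space for all UCT Kirchberg algebras; see also \cite{PGM,DPS26}. Ivanov and Raad \cite[Theorem~1.1]{IR} then removed the twist in the whole stably finite case. Their construction uses complexes of unbounded dimension, and at the end of \cite[\S9]{IR} they leave open whether the unit space can be finite-dimensional and whether $\dad G$ can be finite. We show that both can be achieved at once, and we determine the least possible dimension of the unit space for every algebra.

\begin{theorem}[Main theorem]\label{thm:main}
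Every classifiable $C^*$-algebra $A$ is isomorphic to $C^*(G)$ for a second countable, locally compact Hausdorff, minimal, amenable, principal \'etale groupoid $G$ with
\[
\dad G\le2\qquad\text{and}\qquad
\dim G^{(0)}=\begin{cases}0&\text{if $A$ has real rank zero,}\\ 1&\text{otherwise.}\end{cases}
\]
No $C^*$-diagonal of $A$, twisted or not, has a spectrum of smaller dimension.
\end{theorem}

Principal models which are \emph{ample}, that is, which have a totally disconnected unit space, were known for restricted classes of invariants. Putnam \cite{Pu18} realized a simple noncyclic dimension group as $K_0$ together with a torsion-free $K_1$. Ala, Liao and Tikuisis \cite{ALT} realized the sum of such a dimension group and a subgroup of $\Q/\Z$ as the homology group $H_0$. In the purely infinite case there are the examples of \cite{BCSS} and the models of the Cuntz algebras $\Oc_n$, $n<\infty$, in \cite{SW,ES1,ES2}. Our ample models have no such restrictions, and their homology is as simple as it can be.

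\begin{theorem}[Ample models]\label{thm:ample}
If $A$ is classifiable and has real rank zero, the groupoid of Theorem~\ref{thm:main} can be chosen with $H_0(G)\cong K_0(A)$, $H_1(G)\cong K_1(A)$ and $H_n(G)=0$ for $n\ge2$. Moreover, $A$ has an ample principal model with $\dad G\le1$ if and only if $K_1(A)$ is torsion-free.
\end{theorem}

Thus the constant $2$ in Theorem~\ref{thm:main} cannot be lowered either.

\begin{corollary}[Cantor spectrum]\label{cor:cantor}
A unital classifiable $C^*$-algebra has a $C^*$-diagonal with Cantor spectrum if and only if it has real rank zero, and then it has an untwisted one. This applies to every unital UCT Kirchberg algebra.
\end{corollary}

\subsection{The method of proof}
We start from groupoids with the correct traces and change their $K$-theory on closed sets of measure zero. There are three ingredients.
\begin{enumerate}[label=(\arabic*)]
\item \emph{Gluing} (Sections~\ref{sec:glue} and~\ref{sec:trees}). We adjoin partial homeomorphisms which already belong to the groupoid away from a small closed set. Enlargements of this kind, for AF groupoids, appear in \cite{Pu18,ALT}, and their effect on homology is an excision statement in the spirit of \cite{Pu21,Ma22}. We show that they can be carried out in any minimal principal groupoid on the Cantor set with comparison. They obey a bound on $\dad$ which does not deteriorate under iteration, so we may perform infinitely many of them.
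\item \emph{A groupoid carrying torsion} (Section~\ref{ss:core}). The $\Tor$ term of the K\"unneth formula turns torsion in $H_0$ into torsion in $H_1$. The resulting groupoid is used twice. Gluing it in gives torsion in $K_1$. A one-dimensional cone over it gives torsion in $K_0$ which is carried by diagonal projections (Section~\ref{sec:limit}). The idea of carrying the torsion corrections by diagonal projections is taken from \cite{IR}, and the cone replaces the complexes and coverings used there. The inductive limit is of Goodearl's type \cite{Go}.
\item \emph{Pinching} (Section~\ref{sec:pinch}). As in \cite{El,GLN,Li,IR}, we first add to $K_0$ a dense group of affine functions. We then remove it by identifying countably many pairs of orbits, which creates $K_1$ at the same time. The result is a factor groupoid, as studied by Putnam \cite{Pu21} and Haslehurst \cite{Ha}. We prove the required excision directly. This step is the same for unital and for stably projectionless algebras.
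\end{enumerate}

\subsection{Organization}
Part~I contains the preliminaries and the gluing constructions. Part~II produces the ample models and Part~III the one-dimensional ones. Part~IV realizes arbitrary scales, proves the lower bounds and completes the proofs.

\subsection{Conventions}
From now on \emph{groupoid} means second countable, locally compact Hausdorff, principal \'etale groupoid, and $C^*(G)$ is the reduced algebra. A \emph{Cantor groupoid} is a minimal groupoid whose unit space is a Cantor set. We write $M(G)$ for the set of invariant probability measures, $G^s=G\times(\N\times\N)$ for the stabilization, and $[k]=\{1,\dots,k\}$. Abelian groups are countable, and $T$ is a nonempty metrizable Choquet simplex.

\part*{Part I: Common foundations}

\section{Groupoids, comparison and classification}\label{sec:prelim}

This section states the results which we quote and proves two elementary lemmas.

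\subsection{Germs, dimension and homology}
We regard open bisections as partial homeomorphisms of the unit space, and arrows as their germs. Conversely, the germs of a countably generated pseudogroup form a groupoid in our sense as soon as every element of the pseudogroup is the identity near each of its fixed points. An inclusion of groupoids of germs is automatically open.

Let $\sK\subset G$ be compact. The \emph{$\sK$-components} of a set $U$ of units are the classes of the equivalence relation on $U$ generated by the arrows in $\sK$ with both ends in $U$. For principal groupoids the definition of \cite{GWY} reads as follows: $\dad G\le d$ if, for every compact $\sK$, the set $s(\sK)\cup r(\sK)$ is covered by $d+1$ open sets whose $\sK$-components have uniformly bounded cardinality. This condition passes to increasing unions of open subgroupoids. In the ample case the cover may be taken to be a continuous colouring by $\{0,\dots,d\}$.

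\begin{lemma}\label{lem:open}
For compact $\sK\subset G$ and $N\in\N$, the units whose $\sK$-component in $G^{(0)}$ has at most $N$ points form an open set.
\end{lemma}

\begin{proof}
A unit lies in the complement if and only if it is the source of $N+1$ distinct arrows in the compact set $\bigcup_{j=1}^{N+1}(\sK\cup\sK^{-1})^j$. This condition is closed because $s$ is locally injective.
\end{proof}

In an ample groupoid, \emph{bisection} will mean compact open bisection. We write $\beta\colon V\to V'$, and $V\sim V'$, if $\beta$ has source $V$ and range $V'$. The homology $H_*(G)$ is that of the complex $C_c(G^{(n)},\Z)$ \cite{Ma12}. A bisection defines a $1$-chain. Modulo boundaries, this chain is additive under disjoint unions and under composition, and it vanishes for identity maps. A bisection $\beta\colon V\to V$ has a class $[\beta]\in H_1(G)$.

\begin{theorem}[Facts about groupoids]\label{thm:facts}\leavevmode
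\begin{enumerate}
\item \cite{Bo,Ma12,Ma16} Both $\dad$ and the homology of ample groupoids are unchanged by stabilization and by restriction to an open set which meets every orbit. We have $\dad(G\times G')\le\dad G+\dad G'$. Homology commutes with increasing unions and satisfies the K\"unneth formula.
\item \cite[\S8]{GWY}, \cite{Tu,Wi,Ti} If $\dad G<\infty$, then $G$ is amenable. If moreover $G$ is minimal and $G^{(0)}$ is finite-dimensional without isolated points, then $C^*(G)$ has finite nuclear dimension and is classifiable.
\item \cite{Re80} The densely finite lower semicontinuous traces on $C^*(G)$ correspond bijectively to the invariant Radon measures on $G^{(0)}$.
\item \cite{BDGW}, using \cite{PY}. Let $G$ be ample with $\dad G\le d$. Then $H_n(G)=0$ for $n>d$, and $H_d(G)$ is torsion-free. If $\dad G\le2$ and $H_2(G)=0$, the canonical maps $H_j(G)\to K_j(C^*(G))$, $j=0,1$, are isomorphisms. They send $[V]$ to $[1_V]$ and, for a bisection $\beta\colon G^{(0)}\to G^{(0)}$, send $[\beta]$ to $[1_\beta]$.
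\end{enumerate}
\end{theorem}

\subsection{Classifiable algebras}
Nonzero hereditary subalgebras of $A\otimes\K$, for classifiable $A$, are classifiable and stably isomorphic to $A$. We write $\rho\colon K_0(A)\to\Aff T(A)$ for the pairing with the tracial states.

\begin{theorem}[Facts about classifiable algebras]\label{thm:class}\leavevmode
\begin{enumerate}
\item \cite{Ro02,Ro04} A classifiable algebra is stably finite if it has a nonzero densely finite trace, and is a Kirchberg algebra otherwise. Kirchberg algebras have real rank zero and are unital or stable. In the UCT class the unital ones are classified by $(K_0,[1],K_1)$ and the stable ones by $(K_0,K_1)$.
\item \cite[Theorem~A]{CGSTW} Unital classifiable algebras are classified by $(K_0,[1],K_1,T,\rho)$.
\item \cite[Theorem~14.9]{GL}; see \cite[\S10 and Appendix~A]{IR}. A stably projectionless classifiable algebra has a nonzero hereditary subalgebra whose densely finite lower semicontinuous traces are all bounded and whose tracial states form a nonempty compact simplex. Stably projectionless classifiable algebras with these two properties are classified by $(K_0,K_1,T,\rho)$, and for them $\rho(K_0)$ contains no strictly positive function.
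\item \cite[Theorem~7.2]{Ro04} A unital stably finite classifiable algebra has real rank zero if and only if $\rho(K_0)$ is dense in $\Aff T(A)$.
\item Let $A$ be classifiable and stably finite. Suppose that nonzero $a,a'\in(A\otimes\K)_+$ generate non-unital hereditary subalgebras and that $d_\tau(a)=d_\tau(a')$ for all densely finite lower semicontinuous traces $\tau$. Then these subalgebras are isomorphic.
\end{enumerate}
\end{theorem}

In (e), $d_\tau(a)=\lim_n\tau(a^{1/n})$. The statement combines three results: $A$ has stable rank one \cite{Ro04,FLL}; the elements $a,a'$ are Cuntz equivalent \cite[\S6]{ERS}; and in stable rank one, Cuntz equivalent elements generate isomorphic Hilbert modules \cite[Theorem~3]{CEI}.

\subsection{Comparison}
Let $G$ be a Cantor groupoid on $X$. Each point has clopen neighbourhoods of uniformly small measure, and each nonempty open set has measure bounded below on $M(G)$. We extend measures to $X\times\N$ using counting measure. A class in $H_0(G)$ is \emph{infinitesimal} if every $\mu\in M(G)$ vanishes on it. We say that $G$ has \emph{comparison} if, whenever $P,P'\subset X\times\N$ are nonempty compact open sets with $\mu(P)<\mu(P')$ for all $\mu\in M(G)$, the set $P$ is equivalent in $G^s$ to a proper subset of $P'$. We allow $M(G)=\emptyset$, in which case all conditions on measures are vacuous.

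A \emph{dense triple} $(\Gamma,u,\rho)$ over $T$ consists of an abelian group $\Gamma$, a homomorphism $\rho\colon\Gamma\to\Aff(T)$ with dense range, and $u\in\Gamma$ with $\rho(u)=1$. If $\Gamma$ is torsion-free, the strict order induced by $\rho$ makes it a simple noncyclic dimension group with state space $T$ \cite{EHS} (see \cite[\S4]{IR}). Tail equivalence on a Bratteli diagram of $(\Gamma,u)$ is then a Cantor groupoid $R$ with comparison, the \emph{AF groupoid} of the triple. It satisfies $\dad R=0$, $(H_0(R),[X])=(\Gamma,u)$, and $M(R)=T$ with pairing $\rho$.

The next lemma is familiar for almost finite and purely infinite groupoids from Matui's work; see \cite{Ma12,Ma16}. The cancellation argument is that of the theory of refinement monoids \cite{AGPT}.

\begin{lemma}\label{lem:comp}
Let $G$ be a Cantor groupoid on $X$ with comparison, and let $V\subset X$ be nonempty and clopen.
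\begin{enumerate}
\item If $g\in H_0(G)$ and $0<\mu(g)<\mu(V)$ for all $\mu\in M(G)$, then $g$ is the class of a nonempty proper clopen subset of $V$.
\item Nonempty compact open sets with the same class in $H_0(G)$ are equivalent.
\item Every element of $H_1(G)$ is the class of a bisection $V\to V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $g=[P]-[P']$ with $P,P'$ nonempty. Move $P'$ onto a proper subset of $P$, and then move the complement of that subset properly into $V$.

\emph{Markers.} Let $\beta$ be a bisection of $G^s$, let $Z$ be a compact open subset of its source, and let $N\in\N$. The points $z$ for which $z,\beta z,\dots,\beta^Nz$ are distinct points of $Z$ form a compact open set. Cover it by finitely many compact open subsets $P$ with $P\cap\beta^jP=\emptyset$ for $1\le j\le N$. Go through these in turn, selecting the points which are not within $N$ steps of a point selected earlier. We obtain a compact open $Z_0\subset Z$ with $\mu(Z_0)\le\mu(Z)/N$ for all $\mu$, which meets every segment $z,\dots,\beta^{2N}z$ of distinct points of $Z$.

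(b) The group $H_0(G)$ is the Grothendieck group of the monoid of equivalence classes of compact open subsets of $X\times\N$ \cite{ABBL}. So if $[P]=[P']$, there is $\beta\colon P\sqcup Z\to P'\sqcup Z$, and we may take $P,P',Z$ disjoint and nonempty. If $M(G)=\emptyset$, the nonzero elements of the monoid form a semigroup in which every equation $a+x=b$ is solvable. It is therefore a group, and $P\sim P'$.

Otherwise choose $Z_0$ with $\mu(Z_0)<\mu(P)/2$ for all $\mu$. Following $\beta$ until it first reaches $P'\sqcup Z_0$ takes boundedly many steps and gives a bisection $P\sqcup Z_0\to P'\sqcup Z_0$. Its four parts give relations in the monoid
\[
P=a+b,\qquad P'=a+c,\qquad Z_0=b+d=c+d .
\]
Since $\mu(a)>\mu(Z_0)\ge\mu(d)$, we can write $a=a'+d$. Then $P=a'+d+b=a'+d+c=P'$.

(c) A class is represented by a sum of bisections $\beta_j$ with $\sum1_{s(\beta_j)}=\sum1_{r(\beta_j)}$. Put the $\beta_j$ on different levels of $X\times\N$ and follow them by a change of levels. This represents the class by a single $\beta\colon Z\to Z$. Choose $Z_0$ with $\mu(Z_0)<\mu(V)$ for all $\mu$. Then $Z$ is a finite union of return towers over $Z_0$ and of periodic towers. The periodic towers contribute $0$ because $G$ is principal, so $[\beta]$ is the class of the return map to $Z_0$. Conjugate this map into $V$ and extend it by the identity.
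\end{proof}

\section{Gluing along a closed set}\label{sec:glue}

Let $G$ be an ample groupoid with compact unit space $X$, and let $E$ be an ample groupoid whose unit space is a clopen set $U\subset X$. Let $Y$ be the intersection of a decreasing sequence of $E$-invariant clopen subsets of $U$. Regarding arrows as germs on $X$, assume:
\begin{enumerate}[label=(G\arabic*)]
\item every arrow of $E$ with source outside $Y$ belongs to $G$;
\item every arrow of $G$ with both ends in $Y$ belongs to $E$.
\end{enumerate}
Then $G|_Y=(G\cap E)|_Y$ is an open subgroupoid of the ample groupoid $E|_Y$. Let $G'=G\vee E$ be the groupoid of germs generated by $G$ and $E$. Relative homology means the homology of the quotient complex.

\begin{theorem}[Gluing]\label{thm:glue}\leavevmode
\begin{enumerate}
\item $G'$ is principal, and $G'|_Y=E|_Y$.
\item $H_*(G',G)\cong H_*(E|_Y,G|_Y)$.
\item If $\dad(G|_Y)=0$, then $\dad G'\le\max\{1,\dad G,\dad(E|_Y)\}$.
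\item If $\mu(Y)=0$ for all $\mu\in M(G)$, then $M(G')=M(G)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Consider a product of germs from $G$ and $E$. By (G1) we may assume that all factors from $E$ lie over $Y$. By (G2), whatever stands between two such factors belongs to $E$. So every arrow of $G'\setminus G$ has the form
\begin{equation}\label{eq:normal}
g_1\eta g_2,\qquad g_1,g_2\in G,\quad\eta\in E|_Y .
\end{equation}
If both of its ends are in $Y$, then $g_1,g_2\in E$. If it is a loop, then $g_2g_1\in E$, so its conjugate $\eta g_2g_1$ is a loop in $E$ and hence a unit.

(b) Let $Z$ be the union of the orbits meeting $Y$; by \eqref{eq:normal} this is the same set for $G$ and for $G'$. By (a), a bisection of $G'$ which sends $y\in Y$ into $Y$ agrees with a bisection of $E$ near $y$, and so preserves $Y$ near $y$. Therefore the sets $\beta(Y\cap s(\beta))$, for bisections $\beta$ of $G'$, form a basis of compact open sets for a topology on $Z$. It is finer than the relative topology and induces the original topology on $Y$. We obtain ample groupoids $G\ltimes Z\subset G'\ltimes Z$ in which $Y$ is open and meets every orbit. By Theorem~\ref{thm:facts}(a) and the five lemma, their relative homology is $H_*(E|_Y,G|_Y)$.

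The relative complex of $(G',G)$ is $C_c(G'^{(n)}\setminus G^{(n)},\Z)$. The natural map
\[
(G'\ltimes Z)^{(n)}\setminus(G\ltimes Z)^{(n)}\longrightarrow G'^{(n)}\setminus G^{(n)}
\]
is a continuous bijection. Fix a string in the target and write its entries outside $G$ as in \eqref{eq:normal}. By (G1), a nearby string lies outside $G^{(n)}$ only if one of the corresponding factors from $E$ has its source in $Y$. Hence the string has a neighbourhood with compact preimage, and the map is a homeomorphism. The differentials are given by the same sums over fibres, so the two relative complexes coincide.

(c) The argument follows the pattern of the union theorems for asymptotic dimension \cite{BD}. Let $d$ be the stated maximum and let $\sK\subset G'$ be compact. Choose a finite symmetric set $\mathcal S$ of bisections, each contained in $G$ or in $E$, and $m\ge1$, such that the ends of each arrow in $\sK$ are at distance at most $m$ in the graph on $X$ defined by $\mathcal S$. Write $N_j(P)$ for the $j$-neighbourhood of $P$ in this graph. An \emph{$m$-chain} is a sequence of points with steps of length at most $m$, and $m$-components are defined by such chains. We need a continuous colouring by $\{0,\dots,d\}$ whose monochromatic $m$-components have bounded size.

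\emph{Step 1: bounds along $Y$.} The paths realizing an $m$-chain in the shell $N_{3m}(Y)\setminus N_m(Y)$ stay in $N_{4m}(Y)\setminus Y$, which is compact in $Z$. By (G1) they use a compact set of arrows of $G\ltimes Z$. Since $\dad(G\ltimes Z)=0$, the $m$-components of the shell have at most $D$ points for some $D$. Put $m'=(D+3)m$. Since $\dad(E|_Y)\le d$, there is a continuous colouring $c$ of $Y$ whose monochromatic $m'$-components have at most $D'$ points for some $D'$. Extend $c$ continuously to $X$.

\emph{Step 2: passing to a neighbourhood.} Fix a radius which is large compared with $(D+D')m'$. Each $y\in Y$ has a clopen neighbourhood on which the $\mathcal S$-labelled, $c$-coloured ball of this radius is constant; here principality is used. Shrink the neighbourhood so that each word $\beta$ occurring in the ball lies in $E$ on it if $\beta y\in Y$, and maps it off $Y$ if $\beta y\notin Y$. Finitely many such neighbourhoods cover $Y$. Hence, for a sufficiently small $E$-invariant clopen $W\supset Y$, the ball around each point of $W$ is isomorphic to the ball around a point of $Y$, by a map which preserves $c$ and matches $W$ with $Y$. Both bounds of Step~1 therefore hold with $W$ in place of $Y$.

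\emph{Step 3: the colouring.} Delete the edges given by bisections of $E$ at points of $W$. The remaining edges form a compact subset of $G$. So there is a continuous colouring $c'$ of $X$ whose monochromatic $m'$-components in the reduced graph have bounded size. Now colour
\begin{itemize}
\item a point of $N_m(W)$ by the value of $c$ at a nearest point of $W$, chosen continuously by ordering the words in $\mathcal S$;
\item $N_{2m}(W)\setminus N_m(W)$ by $0$, and $N_{3m}(W)\setminus N_{2m}(W)$ by $1$;
\item the rest of $X$ by $c'$.
\end{itemize}
A step of length at most $m$ from $N_{2m}(W)$ to its complement goes from colour $0$ to colour $1$. So a monochromatic $m$-chain stays on one side. Inside $N_{2m}(W)$, successive visits to $N_m(W)$ are at distance at most $(D+1)m$, so the associated points of $W$ form a $c$-monochromatic $m'$-chain. Outside $N_{2m}(W)$ all connecting paths avoid $W$, so the visits to $X\setminus N_{3m}(W)$ form a $c'$-monochromatic $m'$-chain in the reduced graph. Since the $m$-components of the shell have at most $D$ points, the chain has bounded diameter in both cases. The graph has bounded degree, and (c) follows.

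(d) Away from the null set $Y$, a bisection of $E$ is a countable disjoint union of bisections of $G$.
\end{proof}

\section{Trees and three elementary enlargements}\label{sec:trees}

Call $G'\supset G$ an \emph{admissible enlargement} of a Cantor groupoid $G$ if it has the same unit space and the same invariant measures, and $H_n(G)\to H_n(G')$ is an isomorphism for $n\ge2$. Admissible enlargements inherit comparison, and they are closed under composition and increasing unions. In this section we construct three kinds.

\subsection{Trees}
Let $k=(k_n)_{n\ge1}$ be a sequence of positive integers. Let $\Omega_n=[k_1]\times\dots\times[k_n]$ be the set of words of length $n$, and put
\[
\Omega=\prod_n[k_n],\qquad\wh\Omega=\Omega\sqcup\bigsqcup_{n\ge0}\Omega_n .
\]
We give $\wh\Omega$ the compact topology generated by the singletons of finite words and the sets of all words with a given prefix. The prefix replacements $wv\mapsto w'v$ with $|w|=|w'|$ generate an AF groupoid $\wh\U$ on $\wh\Omega$. Put $\U=\wh\U|_\Omega$. The group $H_0(\U)$ is generated by the classes $e_n$ of the cylinders of length $n$, with relations $e_{n-1}=k_ne_n$. Every nonzero subgroup of $\Q$ is isomorphic to such a group.

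\begin{definition}
A \emph{$k$-tree} in a Cantor groupoid $G$ consists of nonempty clopen sets $V_n$ ($n\ge0$) and bisections $\beta_{n,i}$ ($n\ge1$, $i\in[k_n]$) with source $V_n$ and with disjoint ranges in $V_{n-1}$. For $w=(i_1,\dots,i_n)$ put $\beta_w=\beta_{1,i_1}\cdots\beta_{n,i_n}$. We require:
\begin{enumerate}[label=(T\arabic*)]
\item the \emph{remainders} $W_{n-1}=V_{n-1}\setminus\bigcup_i\beta_{n,i}V_n$ are nonempty;
\item the diameters of the sets $\beta_wV_n$, $|w|=n$, tend to $0$ uniformly;
\item the \emph{end set} $Y=\bigcap_n\bigcup_{|w|=n}\beta_wV_n$ is null for every $\mu\in M(G)$;
\item every arrow of $G$ with both ends in $Y$ is a germ of some $\beta_w\beta_{w'}^{-1}$ with $|w|=|w'|$.
\end{enumerate}
\end{definition}

We have $V_0=Y\sqcup\bigsqcup_w\beta_wW_{|w|}$. Collapsing $\beta_wW_{|w|}$ to $w$ defines a continuous surjection $\kappa\colon V_0\to\wh\Omega$ which identifies $Y$ with $\Omega$ and $G|_Y$ with $\U$.

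\begin{lemma}\label{lem:tree}
Every Cantor groupoid $G$ contains a $k$-tree. Suppose that $G$ has comparison and that $g_n\in H_0(G)$ are infinitesimals with $g_{n-1}=k_ng_n$. Then there are two $k$-trees with $V_0\cap V_0'=\emptyset$ and $[V_n]-[V_n']=g_n$ for all $n$, such that no orbit meets both end sets.
\end{lemma}

\begin{proof}
Write $G$ as an increasing union of compact sets $\sK_n$. Given $V_{n-1}$, pick $x\in V_{n-1}$ and $k_n+1$ distinct points of its orbit in $V_{n-1}$. Let the $\beta_{n,i}$ be bisections taking $x$ to the first $k_n$ of them. By principality, the compact set
\[
\bigcup_{|w|=|w'|=n}\beta_w^{-1}\sK_n\beta_{w'}\ \setminus\ G^{(0)}
\]
contains no loop at $x$. So it contains no arrow with both ends in a small clopen neighbourhood $\tilde V$ of $x$. If $\tilde V$ is small enough, then also the sets $\beta_{n,i}\tilde V$ are disjoint subsets of $V_{n-1}$ which do not cover it, and the sets $\beta_w\tilde V$ have diameters and total measure less than $1/n$. Any nonempty clopen $V_n\subset\tilde V$ will do.

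For two trees, take $x$ and $x'$ in different orbits, and shrink $\tilde V,\tilde V'$ so that no arrow of $\sK_n$ joins a set $\beta_w\tilde V$ to a set $\beta'_{w'}\tilde V'$. Choose a nonempty clopen $V_n'\subset\tilde V'$ with $\mu(V_n')<\mu(\tilde V)$ for all $\mu$. Lemma~\ref{lem:comp}(a) gives $V_n\subset\tilde V$ of class $[V_n']+g_n$. For $n=0$ do the same inside two disjoint nonempty clopen sets.
\end{proof}

\subsection{Killing a class and adding a rank one group}

\begin{proposition}\label{prop:rankone}
Let $G$ be a Cantor groupoid with comparison. In each of the following situations there is an admissible enlargement $G'$ with $\dad G'\le\max\{1,\dad G\}$ and the stated homology.
\begin{enumerate}
\item Given an infinitesimal $g\in H_0(G)$ of infinite order: $H_0(G')=H_0(G)/\Z g$ and $H_1(G')=H_1(G)$.
\item Given an extension $0\to H_1(G)\to\Gamma\to\Lambda\to0$ of abelian groups with $0\ne\Lambda\subset\Q$: $H_0(G')=H_0(G)$, and $H_1(G')\cong\Gamma$ compatibly with the maps from $H_1(G)$.
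\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The construction.} In (a) take $k_n=1$ and $g_n=g$. In (b) take $g_n=0$ and choose $k$ with $H_0(\U)\cong\Lambda$. Choose two trees by Lemma~\ref{lem:tree}. The remainders $W_n,W_n'$ have the same class, so there are bisections $\alpha_n\colon W_n\to W_n'$ of $G$. Define $h\colon V_0\to V_0'$ by
\[
h(\beta_wx)=\beta'_w\alpha_{|w|}x\qquad(x\in W_{|w|}),
\]
and by the identification $Y\cong\Omega\cong Y'$ on the end set. It maps $\beta_wV_n$ onto $\beta_w'V_n'$, so it is a homeomorphism by (T2), and it intertwines the prefix replacements of the two trees. Let $E$ be the groupoid on $V_0\sqcup V_0'$ generated by $h$ and these replacements. It satisfies the hypotheses of Section~\ref{sec:glue} for the set $Y\sqcup Y'$, on which $E$ restricts to $\U\times[2]^2$ and $G$ to $\U\sqcup\U$.

Put $G'=G\vee E$. Theorem~\ref{thm:glue} gives the bound on $\dad$ and $M(G')=M(G)$. It also shows that $H_*(G',G)$ is $H_0(\U)$ in degree $1$ and zero otherwise. The generator $e_n$ is the relative class of $h_n=(\beta_w')^{-1}h\beta_w\colon V_n\to V_n'$, where $|w|=n$. So $G'$ is admissible, and there is an exact sequence
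\[
0\to H_1(G)\to H_1(G')\to H_0(\U)\xrightarrow{\ e_n\mapsto\pm g_n\ }H_0(G)\to H_0(G')\to0 .
\]
This proves (a).

\emph{The extension class.} In (b), fix bisections $\gamma_n\colon V_n'\to V_n$ of $G$. Then $y_n=[\gamma_nh_n]\in H_1(G')$ lifts $e_n$. The map $h_n$ is the disjoint union of $\alpha_n$ and the maps $\beta'_{n+1,i}h_{n+1}\beta_{n+1,i}^{-1}$, so
\[
y_n-k_{n+1}y_{n+1}=\Big[\alpha_n+\gamma_n-k_{n+1}\gamma_{n+1}+\sum_i(\beta'_{n+1,i}-\beta_{n+1,i})\Big]\in H_1(G).
\]
The right side involves no $\alpha_j$ other than $\alpha_n$. By Lemma~\ref{lem:comp}(c), composing $\alpha_n$ with a bisection $W_n\to W_n$ changes it by any desired element. Choose lifts $\tilde e_n\in\Gamma$ of the $e_n$, and choose $\alpha_n$ so that the right side is $\tilde e_n-k_{n+1}\tilde e_{n+1}$. These relations present $\Gamma$ over $H_1(G)$. Hence $\tilde e_n\mapsto y_n$ defines a morphism of extensions, which is an isomorphism by the five lemma.
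\end{proof}

\subsection{A groupoid carrying torsion}\label{ss:core}
Let $G$ be ample with compact unit space $X$. A \emph{thickening} of $G$ is an ample groupoid $\wh G$ with compact unit space $X\sqcup O_1\sqcup O_2\sqcup\cdots$, where the $O_j$ are finite orbits of isolated points and $\wh G|_X=G$.

Every bisection of $G$ extends to one of $\wh G$. Two extensions agree on almost all $O_j$, so any identity between bisections of $G$ persists on almost all $O_j$. An extension may be changed freely on finitely many $O_j$, and we may discard orbits as long as infinitely many remain. Finally, $\dad\wh G\le\dad G$. Indeed, extend a colouring of $X$ and apply Lemma~\ref{lem:open} to the monochromatic arrows of a given compact set: the bound on the components can fail only on finitely many $O_j$.

\begin{lemma}\label{lem:GTheta}
For every abelian torsion group $\Theta$ there is a Cantor groupoid $G_\Theta$ which has a thickening and satisfies $\dad G_\Theta\le1$, $H_0(G_\Theta)\cong\Q\oplus\Theta$ and $H_1(G_\Theta)=0$. It is an admissible enlargement of an AF groupoid with a unique invariant probability measure.
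\end{lemma}

\begin{proof}
Take a surjection $F\to\Q\oplus\Theta$ from a free abelian group, a preimage $u$ of $(1,0)$, and a basis $g^1,g^2,\dots$ of the kernel $N$. The first coordinate makes $(F,u)$ a dense triple over a point. Let $R$ be its AF groupoid. Kill $g^1,g^2,\dots$ successively by Proposition~\ref{prop:rankone}(a), and let $G_\Theta$ be the union. Only the thickening remains to be constructed.

\emph{Thickening $R$.} Fix representatives of the $g^i$ in the Bratteli diagram, and choose increasing levels $n_j$ at which those of $g^1,\dots,g^j$ are available. The measures of the cylinders at level $n_j$ form a strictly positive real vector annihilating these $j$ integer vectors. So some strictly positive integer vector $m_j$ annihilates them too. Let $O_j$ consist of $m_j(v)$ copies of each path from the root to $v$, for all vertices $v$ of level $n_j$. Topologize $X\sqcup\bigsqcup O_j$ by prefixes, with the new points isolated. The prefix replacements and the pair groupoids $O_j\times O_j$ generate a thickening of $R$. If $V,V'\subset X$ are clopen and $[V]-[V']\in N$, then their extensions have equally many points in almost all $O_j$.

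\emph{Thickening a gluing.} Suppose that the current groupoid $G$ has a thickening $\wh G$ on this space. The next step adjoins a homeomorphism $h\colon V\to V'$ between disjoint clopen sets, which lies in $G$ away from one point $y$, and $[V]-[V']\in N$ in $H_0(R)$. Choose clopen sets $V=P_0\supset P_1\supset\cdots$ with intersection $\{y\}$, and put $P_l'=hP_l$. Extend them to decreasing sequences $\wh P_l,\wh P'_l$ with the same intersections. We may assume that $\wh P_0,\wh P_0'$ are disjoint and have equally many points in every $O_j$.

For each $l$, extend the bisection $h|_{P_l\setminus P_{l+1}}$ of $G$. There is a strictly increasing sequence $j(l)$ such that this extension maps $(\wh P_l\setminus\wh P_{l+1})\cap O_j$ onto $(\wh P'_l\setminus\wh P'_{l+1})\cap O_j$ for $j\ge j(l)$. On $\wh P_0\cap O_j$ define $\wh h$ by the extensions with $j(l)\le j$, completed arbitrarily to a bijection onto $\wh P_0'\cap O_j$. Then $\wh h$ maps $\wh P_l\cap O_j$ onto $\wh P'_l\cap O_j$ for $j\ge j(l)$. So it extends $h$ to a homeomorphism which lies in $\wh G$ away from $y$. By Theorem~\ref{thm:glue}(a), adjoining it to $\wh G$ gives a thickening of the next groupoid. The union of these thickenings is a thickening of $G_\Theta$.
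\end{proof}

\begin{proposition}[The torsion groupoid]\label{prop:core}
For every abelian torsion group $\Theta$ there are a sequence $k$ and a groupoid $\wh L\supset\wh\U$ on $\wh\Omega$, having each $\Omega_n$ as an orbit, with the following properties. The restriction $L=\wh L|_\Omega$ is a Cantor groupoid with comparison, $L$ and $\wh L$ have $\dad\le2$, and
\[
H_0(\U)\xrightarrow{\ \cong\ }H_0(L),\qquad H_1(L)\cong\Theta,\qquad H_n(L)=0\quad(n\ge2).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the homology.} Let $L=G_\Theta\times G_{\Q/\Z}$, with unit space $X$. Then $\dad L\le2$, and the K\"unneth formula gives
\[
H_0(L)=(\Q\oplus\Theta)\otimes(\Q\oplus\Q/\Z)=\Q,\qquad H_1(L)=\Tor(\Theta,\Q/\Z)\cong\Theta ,
\]
and no higher homology. The product of the two AF subgroupoids is a minimal AF groupoid with a unique invariant probability measure $\mu$, and $\mu$ is $L$-invariant. So $L$ has comparison, and $\mu$ is injective on $H_0(L)$. By Lemma~\ref{lem:comp}, a nonempty clopen set can be split into $l$ equivalent clopen parts for any $l$. If $l$ is sufficiently divisible, the parts can be chosen to refine a given clopen partition.

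Restricting the product of the two thickenings to $X\sqcup\bigsqcup_jO_j\times O_j'$ gives a thickening $\wh L$. Rename its finite orbits $O_1,O_2,\dots$, and add an orbit $O_0$ consisting of one isolated point.

\emph{Step 2: tree coordinates.} Let $V_0$ be the whole unit space. Discarding and renumbering orbits as we go, we choose clopen sets $V_n$ and bisections $\beta_{n,i}$ of $\wh L$ from $V_n$ into $V_{n-1}$ such that
\begin{itemize}
\item the sets $\beta_wV_n$, $|w|=n$, partition the complement of $O_0\cup\dots\cup O_{n-1}$;
\item for $n\ge1$, their intersections with $X$ have diameter less than $1/n$;
\item $V_n\cap O_n$ is a single point $o_n$.
\end{itemize}
Suppose that $V_n$ has been chosen. By Step~1, any given positive integer divides almost all of the numbers $|V_n\cap O_j|$. After discarding finitely many orbits beyond $O_n$, the number $k_{n+1}=|V_n\cap O_{n+1}|$ is therefore so divisible that $V_n\cap X$ splits into $k_{n+1}$ equivalent parts which are as small as required. Extend the bisections from one part to all the parts. On almost all $O_j$ the extensions have a common source, and their ranges partition $V_n\cap O_j$. Discard the exceptional orbits with $j>n+1$. Redefine the extensions so that the same holds on $O_{n+1}$, with a one-point source, and so that they avoid $O_0,\dots,O_n$. This defines $V_{n+1}$ and the $\beta_{n+1,i}$.

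Sending $\beta_wo_{|w|}$ to $w$, and a point of $X$ to its infinite address, is a continuous bijection onto $\wh\Omega$. It carries $\beta_w\beta_{w'}^{-1}$ to a prefix replacement, so $\wh\U\subset\wh L$. The map $H_0(\U)\to H_0(L)$ is onto because the unit spaces agree, and injective because $\mu$ is injective on $H_0(\U)$.
\end{proof}

\begin{proposition}\label{prop:torsion}
Let $G$ be a Cantor groupoid with $H_0(G)$ torsion-free and $H_1(G)=0$, and let $\Theta$ be an abelian torsion group. There is an admissible enlargement $G'$ with $H_0(G')=H_0(G)$, $H_1(G')\cong\Theta$ and $\dad G'\le\max\{2,\dad G\}$.
\end{proposition}

\begin{proof}
Take $k$ and $\wh L$ from Proposition~\ref{prop:core}, and a $k$-tree in $G$. Lift each bisection $\gamma$ of $\wh L$ along $\kappa$: let it act as $\gamma$ on $Y\cong\Omega$ and as $\beta_{\gamma w}\beta_w^{-1}$ on $\beta_wW_{|w|}$. The lift is a homeomorphism by (T2), and it is the identity near each fixed point. The lifts form a groupoid $E$ on $V_0$ with $E|_Y=L$, for which the sets $\bigcup_{|w|=n}\beta_wV_n$ are invariant. Condition (G1) holds by construction, and (G2) is (T4). By Theorem~\ref{thm:glue}, the relative homology of $G'=G\vee E$ is $H_*(L,\U)$, which is $\Theta$ in degree $1$ and zero otherwise. The boundary map $\Theta\to H_0(G)$ vanishes because its target is torsion-free. The remaining assertions are parts (c) and (d) of that theorem.
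\end{proof}

\part*{Part II: The real rank zero case}

\section{Ample models}\label{sec:ample}

We now combine the three enlargements and apply them to a finite and to a purely infinite starting groupoid.

\begin{theorem}[Ample range theorem]\label{thm:range}
Let $G$ be a Cantor groupoid with comparison, with $\dad G\le1$, $H_0(G)$ free and $H_1(G)=0$. Let $N\subset H_0(G)$ be a group of infinitesimals and let $\Gamma_1$ be an abelian group. There is an admissible enlargement $G'$ with
\[
H_0(G')=H_0(G)/N,\qquad H_1(G')\cong\Gamma_1,\qquad H_n(G')=0\quad(n\ge2),
\]
and $\dad G'\le2$. If $\Gamma_1$ is torsion-free, we can arrange $\dad G'\le1$.
\end{theorem}

\begin{proof}
If the torsion subgroup $\Theta$ of $\Gamma_1$ is nonzero, realize it by Proposition~\ref{prop:torsion}. The preimages of a complete flag in $\Gamma_1\otimes\Q$ form a finite or infinite chain from $\Theta$ with union $\Gamma_1$, whose successive quotients are nonzero subgroups of $\Q$. Realize these extensions one after another by Proposition~\ref{prop:rankone}(b), and take the union. So far $H_0$ is unchanged. Now kill the elements of a basis of the free group $N$ one after another by Proposition~\ref{prop:rankone}(a); each has infinite order modulo the preceding ones. Take the union again.
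\end{proof}

The purely infinite starting groupoid is a skew product of the type introduced in \cite{BCSS} and used in \cite{ES1,ES3}.

\begin{lemma}\label{lem:infinite}
There is a Cantor groupoid $G$ with comparison, $M(G)=\emptyset$, $\dad G\le1$, $H_1(G)=0$ and $H_0(G)$ free of infinite rank.
\end{lemma}

\begin{proof}
Let $\Xi$ be the Cantor set of finite and infinite words in the alphabet $\N$, topologized by the cylinders $w\Xi$ and their complements. Let $\alpha$ be a minimal homeomorphism of a Cantor set $C$. On $X=\Xi\times C$ let $G$ be generated by the maps $s_i(\xi,z)=(i\xi,\alpha z)$. Its arrows are the germs of the maps $s_ws_{w'}^{-1}$. Such a map acts on $C$ by $\alpha^{|w|-|w'|}$, and we call $|w|-|w'|$ its degree. If it has a fixed point, then its degree is $0$ and so $w=w'$. Thus $G$ is principal.

\emph{Comparison.} Every nonempty open set contains a set $w\Xi\times V$ with $V$ nonempty and clopen. Partition $C$ into clopen sets $C_j$ with $\alpha^{n_j}C_j\subset V$ and $n_j>|w|$. If $w_j$ has length $n_j$ and begins with $w$, then $s_{w_j}$ maps $\Xi\times C_j$ into $w\Xi\times V$. Using different letters after $w$, we obtain any number of disjoint copies of $X$ there. This gives minimality, comparison and $M(G)=\emptyset$.

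\emph{Dimension.} A compact set $\sK$ of arrows involves only words of length at most $m$ in the alphabet $[m]$, for some $m$. The action of $\alpha$ has dynamic asymptotic dimension one \cite[Theorem~3.1]{GWY}. So there are a continuous two-colouring of $C$ and $N\in\N$ such that the accumulated degree along any monochromatic $\sK$-path stays in $[-N,N]$. The product along such a path is a germ of $s_vs_{v'}^{-1}$, where $v,v'$ are words in $[m]$ of length at most $2N+m$. Hence $\dad G\le1$.

\emph{Homology.} The algebra $C^*(G)$ is generated by $C(C)$ and isometries $S_i$ with orthogonal ranges satisfying $fS_i=S_i(f\circ\alpha)$, and the degree gives a gauge action. This is a representation of the correspondence $\ell^2(\N)\otimes C(C)$, with left action through $\alpha$, in which no nonzero function acts compactly. By gauge-invariant uniqueness \cite{Ka}, $C^*(G)$ is the Toeplitz algebra of the correspondence, so its $K$-theory is that of $C(C)$ \cite{Pi}. Theorem~\ref{thm:facts}(d) gives $H_0(G)\cong C(C,\Z)$ and $H_1(G)=0$.
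\end{proof}

\begin{proposition}\label{prop:rr0}
Let $A$ be a UCT Kirchberg algebra, or a unital stably finite classifiable algebra of real rank zero. Then $A\cong C^*(G)$ for a minimal ample groupoid $G$ with $\dad G\le2$ and $H_2(G)=0$, and with $\dad G\le1$ if $K_1(A)$ is torsion-free. If $A$ is unital, $G$ is a Cantor groupoid with comparison.
\end{proposition}

\begin{proof}
Let $F\to K_0(A)$ be a surjection from a free abelian group of infinite rank, with kernel $N$. In the stably finite case choose a preimage $u$ of $[1]$. By Theorem~\ref{thm:class}(d), the pairing makes $(F,u)$ a dense triple over $T(A)$, and $N$ is infinitesimal. Apply Theorem~\ref{thm:range} to its AF groupoid, with $\Gamma_1=K_1(A)$. By Theorem~\ref{thm:facts}(b)--(d), the resulting algebra is classifiable and has the invariant of $A$. It is isomorphic to $A$ by Theorem~\ref{thm:class}(b).

In the Kirchberg case apply Theorem~\ref{thm:range} to the groupoid of Lemma~\ref{lem:infinite}. The resulting algebra is classifiable and traceless, and it has the $K$-groups of $A$. If $A$ is stable, stabilize the groupoid. If $A$ is unital, restrict it to a nonempty clopen set of class $[1_A]$, which exists by Lemma~\ref{lem:comp}(a). Now use Theorem~\ref{thm:class}(a).
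\end{proof}

\part*{Part III: The general stably finite case}

\section{The building blocks and the first limit}\label{sec:limit}

Fix a dense triple $(\Gamma,u,\rho)$ over $T$ with $\Gamma$ of infinite rank, and let $\Theta$ be the torsion subgroup of $\Gamma$. We realize the triple by an inductive limit whose stages have many finite orbits. These are needed for the pinching in Section~\ref{sec:pinch}.

\subsection{The cone block}
Take $\wh\U\subset\wh L$ from Proposition~\ref{prop:core}, and put $D_0=C^*(\wh\U)\subset D=C^*(\wh L)$. These are extensions of $C^*(\U)$ and $C^*(L)$ by the same ideal $\bigoplus_nM_{|\Omega_n|}$. The index map vanishes on the torsion group $K_1(C^*(L))\cong\Theta$. By Theorem~\ref{thm:facts}(d) and the six-term sequences,
\begin{equation}\label{eq:KD}
K_0(D_0)\xrightarrow{\ \cong\ }K_0(D),\qquad K_1(D_0)=0,\qquad K_1(D)\cong K_1(C^*(L))\cong\Theta .
\end{equation}
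Every element of $K_1(D)$ is the class of a bisection $\wh\Omega\to\wh\Omega$ of $\wh L$. Indeed, represent it by a bisection $\Omega\to\Omega$ using Lemma~\ref{lem:comp}(c), extend this to $\wh L$, and redefine the extension as the identity on finitely many $\Omega_n$.

Let $\Delta=(\wh\Omega\times[0,1])/(\wh\Omega\times\{1\})$ be the cone, with apex $*$. It is compact and one-dimensional. For a list $\boldsymbol\beta=(\beta_1,\dots,\beta_\nu)$ of bisections $\wh\Omega\to\wh\Omega$ of $\wh L$, let $G(\boldsymbol\beta)$ be the groupoid on $\Delta\times[\nu]$ which is the union of the two open subgroupoids
\[
\big\{(\gamma,t,i,j)\in\wh L\times[0,1)\times[\nu]^2:\ \gamma\in\beta_i^{-1}\wh\U\beta_j\text{ if }t=0\big\},\qquad
\big(\Delta\setminus(\wh\Omega\times\{0\})\big)\times[\nu]^2 .
\]
We call $\beta_i$ the \emph{label} of the sheet $\Delta\times\{i\}$. With $v=\diag(1_{\beta_1},\dots,1_{\beta_\nu})$, the algebra of $G(\boldsymbol\beta)$ is
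\[
B(\boldsymbol\beta)=\{f\in C([0,1],M_\nu(D)):\ f(0)\in v^*M_\nu(D_0)v,\ f(1)\in M_\nu(\C)\}.
\]
Indeed, the reduced norm is the supremum over $t$, and the closure of $C_c(G(\boldsymbol\beta))$ contains $C_0((0,1),M_\nu(D))$ and maps onto the quotient by this ideal.

\begin{lemma}\label{lem:block}
We have $\dad G(\boldsymbol\beta)\le2$ and $K_1(B(\boldsymbol\beta))=0$. There are isomorphisms $K_0(B(\boldsymbol\beta))\cong\Z\oplus\Theta$, compatible with the corner inclusions given by lengthening the list, under which the $i$th sheet has class $(1,[\beta_i])$.
\end{lemma}

\begin{proof}
The arrows in a compact set have their $\wh L$-coordinates in a compact set, and these are units for $t>1-\varepsilon$, for some $\varepsilon>0$. Take a suitable cover of $\wh\Omega$ by three open sets, multiply by $[0,1)\times[\nu]$, and add the invariant set $\{t>1-\varepsilon\}$ to one of them. This proves the first claim.

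Let $B$ be the algebra of the list $(\mathrm{id})$. It is an extension of $D_0\oplus\C$ by $C_0((0,1),D)$. So \eqref{eq:KD} gives $K_1(B)=0$ and $K_0(B)=\Z[1]\oplus K_1(D)$. Consider the full Hilbert $B$-modules
\[
P_\beta=\{f\in C([0,1],D):\ f(0)\in1_\beta^*D_0,\ f(1)\in\C\}.
\]
Each is obtained by patching free modules of rank one along a unitary. By Milnor's description of the Mayer--Vietoris boundary map \cite[\S\S2--3]{Mi}, $P_\beta$ is finitely generated and projective, and $[P_\beta]-[1]$ is $[1_\beta]\in K_1(D)$ up to a universal sign, which we absorb into the identification. Finally, $B(\boldsymbol\beta)$ is the endomorphism algebra of $\bigoplus_iP_{\beta_i}$, and this Morita equivalence gives the required isomorphisms.
\end{proof}

\subsection{The connecting maps}
Enumerate $\N\times(\Q\cap(0,1))$ as $(m_l,t_l)_{l\ge1}$. Present the dimension group $\Gamma/\Theta$ as $\varinjlim(\Z^{I_n},C_n)$, where $I_0$ is a single vertex representing the image of $u$. As the group is simple and has infinite rank, we may assume after telescoping that $|I_n|\ge2$ for $n\ge1$ and that all entries of $C_n$ exceed $n+1+\sum_{l\le n}|\Omega_{m_l}|$. Choose lifts $\ell_n\colon\Z^{I_n}\to\Gamma$ with $\ell_0(1)=u$, and put
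\[
\epsilon_n=\ell_n-\ell_{n+1}C_n\colon\Z^{I_n}\to\Theta .
\]
For $n\ge1$ distinguish a vertex $v_n\in I_n$.

We define $A_n=C^*(G_n)$ and unital embeddings $A_n\to A_{n+1}$ inductively, starting with $A_0=\C$. The algebra $A_n$ has a cone block $B(\boldsymbol\beta_n)$ with $\nu_n$ sheets at $v_n$, and a matrix algebra at every other vertex. For $a\in A_n$ let $a_v$ be its component at $v$ if $v\ne v_n$, and let $a_{v_n}$ be the value of its cone component at $t=1$. The components of the image of $a$ are the following block diagonal sums, which also determine the sizes and labels at stage $n+1$.
\begin{itemize}
\item \emph{At $v_{n+1}$.} One copy of the cone component of $a$, with its labels; $(C_n)_{v_{n+1}v_n}-1$ constant copies of $a_{v_n}$; and $(C_n)_{v_{n+1}v}$ constant copies of $a_v$ for $v\ne v_n$. For each $v\in I_n$, the sheets of exactly one constant copy of $a_v$ get a common label of class $\epsilon_n(e_v)$, where $e_v$ is the basis vector. All other new sheets get the identity label.
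\item \emph{At $w\ne v_{n+1}$.} $(C_n)_{wv}$ copies of $a_v$ for $v\neq v_n$; the representations of the cone component on the orbits $\Omega_{m_l}\times\{t_l\}\times[\nu_n]$ for $l\le n$; and $(C_n)_{wv_n}-\sum_{l\le n}|\Omega_{m_l}|$ copies of $a_{v_n}$.
\end{itemize}
For $n=0$ the terms involving $v_n$ are absent. A constant block satisfies the condition at $t=0$ because its sheets have a common label.

Write $X_n$ for the unit space of $G_n$. The embedding is induced by a continuous surjection $X_{n+1}\to X_n$ and an action of $G_n$ on $X_{n+1}$ for which $G_n\ltimes X_{n+1}$ is an open subgroupoid of $G_{n+1}$. Put $X=\varprojlim X_n$, with projections $p_n$, and let $G$ be the increasing union of the groupoids $G_n\ltimes X$. Then $G$ is principal, and $A_\infty=\varinjlim A_n$ is $C^*(G)$, as in \cite{BL,Li}. We regard the $A_n$ as subalgebras of $A_\infty$.

\begin{lemma}\label{lem:invariant}
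We have $(K_0(A_\infty),[1])\cong(\Gamma,u)$, $K_1(A_\infty)=0$, and $T(A_\infty)\cong T$ with pairing $\rho$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:block}, $K_1(A_n)=0$ and $K_0(A_n)=\Z^{I_n}\oplus\Theta$ for $n\ge1$, with connecting maps $(x,y)\mapsto(C_nx,\,y+\epsilon_nx)$. The maps $(x,y)\mapsto\ell_nx+y$ are compatible with these, and they induce an isomorphism onto $\Gamma$ by the five lemma. The unit comes from $A_0$, so its class is $u$.

A tracial state induces a state of the dimension group $\Gamma/\Theta$, that is, a point of $T$. This gives a continuous affine map $T(A_\infty)\to T$ compatible with the pairings. For a point of $T$, the corresponding weights on $I_n$ define a tracial state of $A_n$ through the maps $a\mapsto a_v$. A cluster point of these states is a preimage, so the map is onto.

For injectivity, write the image in $A_{n+1}$ of $a\in A_n$ as the copy of its cone component plus the rest. The rest lies in a finite-dimensional subalgebra, so its trace is determined by the pairing. All sheets of a cone block have the same trace, so the first part lies in a corner of trace at most $1/(C_n)_{v_{n+1}v_n}<1/n$. Two tracial states with the same pairing therefore differ by at most $2/n$ in norm on $A_n$ for every $n$, and hence are equal.
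\end{proof}

\subsection{Finite orbits}
Let $\Oc_n$ be the following set of finite orbits of $G_n$: the \emph{matrix orbits}, which belong to the matrix summands; the \emph{apex orbit} $o^n_*=\{*\}\times[\nu_n]$; and the orbits $o^n_l=\Omega_{m_l}\times\{t_l\}\times[\nu_n]$, $l\ge1$. Their union is dense in $X_n$. Each orbit of the action of $G_n$ on $X_{n+1}$, or on $X$, maps bijectively onto an orbit in $X_n$, and we call it a \emph{copy} of that orbit. A member of $\Oc_{n+1}$ is a union of copies of members of $\Oc_n$. This defines a homomorphism $\res\colon\Z[\Oc_{n+1}]\to\Z[\Oc_n]$. Each finite orbit gives a finite-dimensional representation, so every $\sigma\in\Z[\Oc_n]$ induces a map $\sigma_*\colon K_0(A_n)\to\Z$.

Call an orbit of $G$ \emph{regular} if it contains a point $x$ such that every $p_n(x)$ lies in a matrix orbit. Such points form a Cantor set, so there are uncountably many regular orbits. A regular orbit is the increasing union of the $G_n$-orbits of $x$. Hence, for every $n$, it is a union of copies of members of $\Oc_n$.

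\begin{lemma}\label{lem:orbits}\leavevmode
\begin{enumerate}
\item Every orbit of $G$ contains infinitely many copies of each member of each $\Oc_n$. In particular, $G$ is minimal and $X$ has no isolated points.
\item For every homomorphism $\delta\colon\Gamma\to\Z$ there are $\sigma_n\in\Z[\Oc_n]$ with $\res\sigma_{n+1}=\sigma_n$, such that $(\sigma_n)_*$ is the map induced by $\delta$ on $K_0(A_n)$. We may take $\sigma_n=0$ whenever this map is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Every orbit of $G_{m+1}$ contains at least two copies of each matrix orbit of stage $m$. A matrix orbit of stage $m+1$ contains copies of $o_*^m$ and of $o_l^m$ for $l\le m$, and these contain copies of $o_*^n$ and $o_l^n$ for $1\le n\le m$. This gives the first assertion. So all orbits are infinite and dense in the compact space $X$.

(b) The map $\Z[\Oc_n]\to\Hom(K_0(A_n),\Z)=\Z^{I_n}$ sends the matrix orbits and the apex orbit to a basis. Its kernel is generated by the elements $o_l^n-|\Omega_{m_l}|\,o_*^n$. The constant blocks cancel in such a difference, so $\res$ maps each of these generators at stage $n+1$ to the corresponding one at stage $n$. Thus $\res$ maps kernel onto kernel. Given $\sigma_n$, take any element of $\Z[\Oc_{n+1}]$ which induces the right map, and correct it by an element of the kernel.
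\end{proof}

\section{Pinching orbits}\label{sec:pinch}

We keep the notation of Section~\ref{sec:limit}, and write $\Z^{(\N)}$ for the direct sum of countably many copies of $\Z$.

\begin{theorem}[Pinching]\label{thm:pinch}
For every homomorphism $\delta\colon\Gamma\to\Z^{(\N)}$ there are a minimal groupoid $G'$, whose unit space $X'$ has no isolated points, and an embedding $A'=C^*(G')\subset A_\infty$, with the following properties.
\begin{enumerate}
\item The embedding induces $K_0(A')\cong\ker\delta$, and $K_1(A')\cong\coker\delta$. It is unital if $\delta(u)=0$.
\item $\dim X'\le1$ and $\dad G'\le2$.
\item All densely finite lower semicontinuous traces on $A'$ are bounded, and restriction is an affine homeomorphism $T(A_\infty)\to T(A')$.
\item Every strictly positive function in $\rho(\Gamma)$ has the form $\mu\mapsto\mu(U)$ for an open set $U\subset X'\times\N$.
\end{enumerate}
\end{theorem}

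\subsection{The quotient groupoid}
Let $\delta_i$ be the coordinates of $\delta$. After changing signs we may assume that $\delta_i(u)\ge0$. Choose $\sigma_{i,n}$ for $\delta_i$ by Lemma~\ref{lem:orbits}(b), and choose pairwise distinct regular orbits $Z_i^+,Z_i^-$ ($i\in\N$). A finite $G_n$-invariant subset $S$ of a regular orbit has a class $[S]\in\Z[\Oc_n]$. By Lemma~\ref{lem:orbits}(a) we can exhaust $Z_i^\pm$ by increasing finite $G_n$-invariant sets $S^\pm_{i,n}$ with
\begin{equation}\label{eq:S}
[S^+_{i,n}]-[S^-_{i,n}]=\sigma_{i,n} .
\end{equation}
Indeed, at each stage we first take any invariant sets which are large enough, and then add copies of orbits to correct the difference. We take $S^-_{i,0}=\emptyset$, and we take $S^\pm_{i,n}=\emptyset$ as long as $n<i$ and $\delta_i$ vanishes on $K_0(A_n)$. Since $K_0(A_n)$ is finitely generated modulo torsion, the sets $S_n^\pm=\bigcup_iS^\pm_{i,n}$ are finite. Put $S^\pm=\bigcup_iZ_i^\pm$. Note that $S_0^+=\emptyset$ if $\delta(u)=0$.

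By \eqref{eq:S}, the sets $S^+_{i,n+1}\setminus S^+_{i,n}$ and $S^-_{i,n+1}\setminus S^-_{i,n}$ have the same class in $\Z[\Oc_n]$. So there is a $G_n$-equivariant bijection between them which commutes with $p_n$. Together these give a bijection $b\colon S^+\setminus S_0^+\to S^-$, with $b(S_n^+\setminus S_0^+)=S_n^-$, such that for every $n$
\begin{equation}\label{eq:b}
b\text{ is $G_n$-equivariant and }p_n\circ b=p_n\quad\text{on }S^+\setminus S_n^+ .
\end{equation}
For an arrow $\gamma$ with both ends in $S^+\setminus S_0^+$, let $b\gamma$ be the arrow from $b(s\gamma)$ to $b(r\gamma)$. If $\gamma=(g,x)\in G_n\ltimes X$ and $x\notin S^+_n$, then $b\gamma=(g,bx)$. Only finitely many arrows of $G_n\ltimes X$ start in a given $S_m^\pm$. It follows from \eqref{eq:b} that, for distinct arrows $\gamma_j$ in the domain of $b$,
\begin{equation}\label{eq:null}
\gamma_j\to\gamma\quad\text{if and only if}\quad b\gamma_j\to\gamma .
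\end{equation}

Let $X^\circ=X\setminus S_0^+$ and $G^\circ=G|_{X^\circ}$. Let $q\colon G^\circ\to G'$ be the quotient map identifying each $\gamma$ with $b\gamma$, and put $X'=q(X^\circ)$. By \eqref{eq:null}, saturations of closed sets are closed. So $q$ is a closed map with finite fibres. Hence it is proper, and $G'$ is second countable, locally compact and Hausdorff. Algebraically, $G'$ is an equivalence relation on $X'$, and $q$ is bijective on source fibres.

Each fibre of $q$ lies in an open bisection, because $\gamma$ and $b\gamma$ have different sources and different ranges. As $q$ is closed, the fibre has a neighbourhood basis of saturated open bisections. These are closed under products and inverses, their sources and ranges are saturated, and they commute with $b$. So they descend to a pseudogroup on $X'$ whose groupoid of germs is $G'$. Thus $G'$ is a groupoid in our sense. It is minimal, and $X'$ has no isolated points, because the same is true of $G$ and $X$. Composition with $q$ preserves reduced norms and gives the embedding $A'=C^*(G')\subset C^*(G^\circ)\subset A_\infty$, which is unital if $S_0^+=\emptyset$.

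\subsection{Two representations and a cone}
Let $\pi^+$ be the representation of $A_\infty$ on $\ell^2(S^+)$. Let $\pi^-$ be its representation on $\ell^2(S^-)$, transported to $\ell^2(S^+\setminus S_0^+)$ by $b$ and extended by zero. Put
\[
\J=\bigoplus_i\K(\ell^2(Z_i^+)),\qquad\J_n=\bigoplus_i\K(\ell^2(S^+_{i,n})),
\]
with matrix units $E_{zz'}$. For $a\in A_n$ the space $\ell^2(S_n^+)$ reduces both $\pi^+(a)$ and $\pi^-(a)$, and by \eqref{eq:b} they agree on its complement. So their difference lies in $\J_n$.

Clearly $\pi^+=\pi^-$ on $A'$. Conversely,
\begin{equation}\label{eq:equalizer}
a\in C_c(G)\text{ and }\pi^+(a)=\pi^-(a)\quad\Longrightarrow\quad a\in A' .
\end{equation}
Indeed, such an $a$ is $b$-invariant and vanishes on all arrows with an end in $S_0^+$. If $(f_j)$ is an approximate unit in $C_c(X')$, the functions $f_jaf_j$ lie in $C_c(G')$ and converge uniformly to $a$, with supports in a fixed compact set. So they converge in norm.

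\begin{lemma}\label{lem:cone}
For each $n$ there are $m\ge n$ and a $*$-homomorphism $\theta\colon C_0((0,1],\J_n)\to A_\infty$ with values in $C_c(G)$, such that for all $g$ and all $a\in A_n$:
\begin{enumerate}
\item $a\,\theta(g)=\theta(\pi^+(a)g)$;
\item $\pi^+\theta(g)=g(1)+\pi^-\theta(g)$, and $\pi^-\theta(g)$ vanishes on $\ell^2(S_m^+)$.
\end{enumerate}
Moreover, for $z\in S_n^+$ the elements $\chi_z=\theta(t\mapsto tE_{zz})$ are functions $X\to[0,1]$ with disjoint supports, $\chi_z$ is supported in $p_n^{-1}(p_nz)$, and $\chi_z^{-1}(1)=\{z\}$.
\end{lemma}

\begin{proof}
Choose $m$ so large that $p_m$ is injective on $S_n^+$ and each $S^+_{i,n}$ lies in a single copy of a matrix orbit of stage $m$. For $z,z'\in S_{i,n}^+$ let $e_{zz'}\in A_m$ be the matrix unit at $(p_mz,p_mz')$. Then $e_{zz}$ is the indicator function of the clopen set $p_m^{-1}(p_mz)$. Since $S^+_{i,n}$ is $G_n$-invariant,
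\[
ae_{zz'}=\sum_w\pi^+(a)_{wz}\,e_{wz'}\qquad(a\in A_n).
\]

Pick $z_i$ in each nonempty $S^+_{i,n}$. The quotient of $X$ by all pairs $\{w,bw\}$ with $w\ne z_i$ is compact and metrizable, by \eqref{eq:null}. So there is a continuous $\chi\colon X\to[0,1]$ which is constant on these pairs, equals $1$ exactly at $z_i$, and vanishes outside $p_m^{-1}(p_mz_i)$ and on $(S_m^+\cup S_m^-)\setminus\{z_i\}$. For $g\in C_0((0,1])$ and $z,z'\in S^+_{i,n}$ put
\[
\theta(g\otimes E_{zz'})=e_{zz_i}\,g(\chi)\,e_{z_iz'} .
\]
This defines a $*$-homomorphism which satisfies (a) and the last assertion. The space $\ell^2(S_m^+)$ reduces all three factors in both representations, and on its complement $\pi^+$ and $\pi^-$ agree on each factor. On $\ell^2(S_m^+)$ we have $\pi^+(g(\chi))=g(1)E_{z_iz_i}$ and $\pi^-(g(\chi))=0$. This gives (b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pinch}}
\emph{Step 1: the homotopy equalizer.} Let $\M$ be the $C^*$-algebra of pairs $(f,a)$, where $a\in A_\infty$ and $f\colon[0,1]\to\pi^+(a)+\J$ is a continuous path from $\pi^+(a)$ to $\pi^-(a)$. Let $\M_n$ be the subalgebra where $a\in A_n$ and $f-f(0)$ takes values in $\J_n$. There is an extension
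\[
0\to C_0((0,1),\J)\to\M\to A_\infty\to0 .
\]
The union of the $\M_n$ is dense, since its closure contains the ideal and maps onto the quotient. On $K_0(A_n)$ the boundary map into $K_0(\J)=\Z^{(\N)}$ is, up to sign, the difference of the maps induced by $\pi^+$ and $\pi^-$ on $\ell^2(S_n^+)$. By \eqref{eq:S} it is $\pm\delta$. As $K_1(A_\infty)=0$, we obtain $K_0(\M)=\ker\delta$ and $K_1(\M)=\coker\delta$. For (a) it remains to show that $\iota\colon A'\to\M$, $a\mapsto(\pi^+(a),a)$, is an isomorphism on $K$-theory.

\emph{Step 2: surjectivity.} With $\theta$ as in Lemma~\ref{lem:cone}, define
\[
\Phi_n(f,a)=a+\theta(f-f(0))\qquad((f,a)\in\M_n).
\]
By Lemma~\ref{lem:cone}(a) this is a $*$-homomorphism. By Lemma~\ref{lem:cone}(b), $\pi^+\Phi_n=\pi^-\Phi_n$. So $\Phi_n$ takes values in $A'$, by \eqref{eq:equalizer} for $a\in C_c(G_n)$ and then by density. For $\lambda\in[0,1]$ put $g_\lambda(t)=f(\lambda t)-f(0)$ and
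\[
a_\lambda=a+\theta(g_\lambda),\qquad f_\lambda(t)=f(\lambda+(1-\lambda)t)+\pi^-\theta(g_\lambda).
\]
Lemma~\ref{lem:cone}(b) shows that $(f_\lambda,a_\lambda)\in\M$. The map $(f,a)\mapsto a_\lambda$ is multiplicative, as for $\Phi_n$. So is $(f,a)\mapsto f_\lambda(t)$, because $f_\lambda(t)$ equals $f(\lambda+(1-\lambda)t)$ on $\ell^2(S_m^+)$ and $\pi^-(a_\lambda)$ on the complement. We thus have a homotopy from the inclusion $\M_n\to\M$ to $\iota\circ\Phi_n$. Hence $\iota_*$ is onto.

\emph{Step 3: injectivity.} Suppose that $a'\in A'$, $(f,a)\in\M_n$ and $\|(f,a)-\iota(a')\|\le\varepsilon$. Then $\|f-f(0)\|\le2\varepsilon$, and so $\|\Phi_n(f,a)-a'\|\le3\varepsilon$. The same holds for matrices over the unitizations. Now represent an element of $\ker\iota_*$ by a projection or unitary $w$ over the unitization of $A'$. For large $n$ there is a projection or unitary $w_n$ over the unitization of $\M_n$ with $\|w_n-\iota(w)\|<\frac13$, which represents $0$ in $K_*(\M_n)$. Then $\Phi_n(w_n)$ represents $0$ and is at distance less than $1$ from $w$. This proves (a).

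\emph{Step 4: covering dimension.} Let $\bar q\colon X\to\bar X$ be the quotient by all pairs $\{z,bz\}$. Then $\bar X$ is compact and metrizable, and $X'$ is an open subset of it. Let $P_n$ be $X_n$ with an arc attached from $p_n(z)$ to $p_n(bz)$ for each $z\in S_n^+\setminus S_0^+$. It has dimension at most one. Define $\psi_n\colon X\to P_n$ by sending $x$ to the point with parameter $\chi_z(x)$ on the arc of $z$ if $\chi_z(x)>0$ for such a $z$, and to $p_n(x)$ otherwise. This map is continuous.

By Lemma~\ref{lem:cone}(b), $\chi_z$ vanishes on $(S_m^+\cup S_m^-)\setminus\{z\}$ and is constant on all pairs other than $\{z,bz\}$. Together with \eqref{eq:b}, this shows that $\psi_n$ is constant on all pairs, so it descends to $\bar X$. Since $\chi_z^{-1}(1)=\{z\}$ and $\bar q(z)=\bar q(bz)$, each fibre of the descended map lies in a set $\bar q(p_n^{-1}(\xi))$ with $\xi\in X_n$. The diameters of these sets tend to $0$ uniformly. A compact metric space which admits maps with arbitrarily small fibres to compact spaces of dimension at most one has dimension at most one. Hence $\dim X'\le1$.

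\emph{Step 5: dynamic asymptotic dimension.} Let $\sK\subset G'$ be compact. Then $q^{-1}(\sK)$ is a compact subset of some $G_n\ltimes X$. By Lemma~\ref{lem:block}, $X_n$ is covered by three open sets with bounded components for the image of $q^{-1}(\sK)$ in $G_n$. Pull them back to $X$ and remove $S_n^+\cup S_n^-$. By \eqref{eq:b} the resulting sets are saturated. Their images in $X'$ are open and have bounded $\sK$-components, because $\sK$-paths lift along $q$. Only finitely many points are left uncovered, and their $\sK$-components in $X'$ have at most $N=|S_n^-|$ points. Add to the first set all points whose $\sK$-component in $X'$ has at most $N$ points. By Lemma~\ref{lem:open} this keeps it open, and its components stay bounded. This proves (b).

\emph{Step 6: traces and open sets.} Invariant Radon measures of a minimal groupoid without isolated points have no atoms. The proper map $q$ is a Borel isomorphism of groupoids outside countable invariant sets. So it matches the invariant Radon measures on $X'$ with those on $X^\circ$. As $X^\circ$ is open and meets every orbit, the latter are the restrictions of the invariant Radon measures on the compact space $X$, and they have the same total mass. Theorem~\ref{thm:facts}(c) and compactness of $T(A_\infty)$ now give (c).

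A strictly positive element of $\rho(\Gamma)$ comes from a nonnegative vector in some $\Z^{I_n}$. It is therefore a finite sum of functions $\mu\mapsto\mu(p_n^{-1}(V))$ with $V\subset X_n$ clopen. Removing $S_n^+\cup S_n^-$ makes the sets $p_n^{-1}(V)$ saturated without changing their measures. Placing their images on different levels of $X'\times\N$ gives (d).\qed

\subsection{The range of the invariant}

\begin{proposition}\label{prop:onedim}
Let $A$ be a stably finite classifiable algebra which is unital, or which is stably projectionless with the two trace properties in Theorem~\ref{thm:class}(c). Then $A\cong C^*(G')$ for a groupoid $G'$ as in Theorem~\ref{thm:pinch}.
\end{proposition}

\begin{proof}
Choose an exact sequence $0\to F\to\Z^{(\N)}\to K_1(A)\to0$ with $F$ of infinite rank. Put $\Gamma=K_0(A)\oplus F$, and let $\delta$ be zero on $K_0(A)$ and the inclusion on $F$. Extend the pairing of $A$ to $\Gamma$ by sending a basis of $F$ to a dense sequence in $\Aff T(A)$ which contains $1$. Let $u=[1_A]$ if $A$ is unital. Otherwise let $u$ be a basis element of $F$ with $\rho(u)=1$.

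By Theorem~\ref{thm:pinch}, Lemma~\ref{lem:invariant} and Theorem~\ref{thm:facts}(b), $C^*(G')$ is classifiable and has the same $(K_0,K_1,T,\rho)$ as $A$. In the unital case it is unital with unit class $[1_A]$, and Theorem~\ref{thm:class}(b) applies. In the other case it is stably projectionless, since a nonzero projection would give a strictly positive function in $\rho(K_0(A))$. Then Theorem~\ref{thm:class}(c) applies.
\end{proof}

\part*{Part IV: Scales and optimality}

\section{Completing the proofs}

Two tasks remain: the lower bound for the dimension of a diagonal, and the passage to arbitrary non-unital algebras.

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
A classifiable $C^*$-algebra which has a $C^*$-diagonal with totally disconnected spectrum has real rank zero.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:class}(a) we may assume that the algebra $A$ is stably finite. Real rank zero is invariant under stable isomorphism, so we may cut by a nonzero projection of the diagonal and assume that $A$ is unital. The Weyl groupoid is then a Cantor groupoid. Tracial states restrict to invariant measures, and by principality they are determined by these.

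Let $V$ be nonempty and clopen, and let $n,N\in\N$. Choose a nonempty clopen $W$ with $\mu(W)\le1/N$ for all invariant probability measures $\mu$. Cut $V$ into finitely many clopen pieces, each equivalent to a subset of $W$, and partition $W$ according to these subsets. Then $V$ is a disjoint union of $h_j$ copies of $W_j$, where the $W_j$ are the parts of $W$. Keeping $\lfloor h_j/n\rfloor$ copies of each gives a clopen set $V'$ with $|\mu(V')-\mu(V)/n|\le1/N$ for all $\mu$.

So the closure of $\rho(K_0(A))$ contains the real span of the functions $\tau\mapsto\tau(1_V)$. This span contains the constants and separates traces, so it is dense in $\Aff T(A)$. Theorem~\ref{thm:class}(d) finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Kirchberg algebras are covered by Proposition~\ref{prop:rr0}, so let $A$ be stably finite. If $A$ is unital put $A_c=A$. Otherwise let $A_c$ be a nonzero unital corner of $A\otimes\K$ if there is one, and a hereditary subalgebra as in Theorem~\ref{thm:class}(c) if there is none. If $A$ has real rank zero, then $A_c$ is unital of real rank zero, and we take the model $G_c$ of $A_c$ from Proposition~\ref{prop:rr0}. Otherwise we take the one from Proposition~\ref{prop:onedim}. For unital $A$ put $G=G_c$.

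\emph{The scale.} For non-unital $A$ we realize the scale in the diagonal, as is done in \cite{Li,IR}. Write $T=T(A_c)=M(G_c)$. The algebra $A$ is isomorphic to the hereditary subalgebra generated by some positive $a\in A_c\otimes\K=C^*(G_c^s)$. The function $\tau\mapsto d_\tau(a)$ from $T$ to $(0,\infty]$ is affine and lower semicontinuous. So it is the supremum of continuous affine functions $0<f_1<f_2<\cdots$ \cite[\S I.1]{Alf}.

There is a dense subgroup of $\Aff(T)$ each of whose strictly positive elements is the measure function of an open subset of $G_c^{(0)}\times\N$. For the ample model this is $\rho(H_0(G_c))$, by comparison. For the other model it is given by Theorem~\ref{thm:pinch}(d). Choose $f_j'$ in this subgroup with $f_j<f_j'<f_{j+1}$, and put $f_0'=0$. Realize $f_j'-f'_{j-1}$ by an open set $U_j$, using disjoint sets of levels for different $j$.

The open set $U=\bigsqcup_jU_j$ is not compact, and its measure function is $\tau\mapsto d_\tau(a)$. Put $G=G_c^s|_U$. A strictly positive function $a'\in C_0(U)$ generates the non-unital hereditary subalgebra $C^*(G)$ of $C^*(G_c^s)$, and $d_\tau(a')=d_\tau(a)$ for all $\tau$. By Theorem~\ref{thm:class}(e), $A\cong C^*(G)$.

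\emph{The dimensions.} In all cases $G$ is minimal. By Theorem~\ref{thm:facts}(a),(b), it has $\dad G\le2$ and is amenable. Its unit space has dimension $0$ if $A$ has real rank zero, and dimension at most $1$ otherwise. In the second case Proposition~\ref{prop:lower} shows that every diagonal of $A$, including ours, has a spectrum of dimension at least $1$.\qed

\subsection{Proofs of Theorem~\ref{thm:ample} and Corollary~\ref{cor:cantor}}
Let $A$ have real rank zero. The model just constructed is either a groupoid from Proposition~\ref{prop:rr0} or an open restriction of the stabilization of one. By Theorem~\ref{thm:facts}(a), it has $H_2(G)=0$, and $\dad G\le1$ if $K_1(A)$ is torsion-free. Theorem~\ref{thm:facts}(d) identifies its homology. Conversely, if $A\cong C^*(G)$ with $G$ ample and $\dad G\le1$, then Theorem~\ref{thm:facts}(d) shows that $K_1(A)\cong H_1(G)$ is torsion-free. This proves Theorem~\ref{thm:ample}.

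The spectrum of a diagonal in a unital classifiable algebra is compact and metrizable. It has no isolated points, since the algebra is simple and infinite-dimensional. So it is a Cantor set exactly when it has dimension zero, and Corollary~\ref{cor:cantor} follows from Theorem~\ref{thm:main}.\qed

\end{document}
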